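\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{A linear lower bound for coverings by simplices,\\
and the optimal constant in the Frobenius problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(a)$ be the largest integer that is not a positive integer combination of the coprime positive integers $a_1,\dots,a_N$, and put $d=N-1$. Aliev and Gruber showed that the best constant in $f(a)\ge\rho_d(a_1\cdots a_N)^{1/d}$ is $\rho_d=(d!\,\theta_d)^{1/d}$, where $\theta_d$ is the lattice covering density of the $d$-simplex. The known lower bounds for $\theta_d$ tend to $1$ as $d\to\infty$. We prove $\theta_d>(d+1)/e$ for all $d$, and $\theta_d\ge(e^{-\gamma}-o(1))d$. These bounds hold for all coverings by translates, and they are best possible up to a factor $(\log d)^{1+o(1)}$. It follows that
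$\rho_d=\frac de+\frac{3}{2e}\log d+O(\log\log d)$.
We also determine, up to an additive $o(1)$, the best constant in the analogous lower bound for the number of non-representable integers.
\end{abstract}

\section{Introduction}

Throughout, $N=d+1\ge2$, and $a=(a_1,\dots,a_N)$ is a vector of positive integers with greatest common divisor $1$. An integer is \emph{representable} if it is a non-negative integer combination of the $a_i$. Let $g(a)$ be the largest non-representable integer, and put
\[
f(a)=g(a)+a_1+\dots+a_N,\qquad
\rho_d=\inf_a\frac{f(a)}{(a_1\cdots a_N)^{1/d}} .
\]
Let $\Delta=\{x\in\R^d: x_i\ge0,\ \sum x_i\le1\}$, and let $\theta_d$ be the least density of a lattice covering of $\R^d$ by $\Delta$. Euler's constant is denoted by $\gamma$. All implied constants are absolute.

\subsection{Previous results}

The main theorem of Aliev and Gruber \cite{AG} identifies $\rho_d$ with the absolute inhomogeneous minimum of $\Delta$. Equivalently,
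\begin{equation}\label{eq:AG}
\rho_d=(d!\,\theta_d)^{1/d}.
\end{equation}
From $\theta_d>1$ for $d\ge2$ they deduced the strict form of R\"odseth's inequality \cite{Ro},
\begin{equation}\label{eq:Ro}
f(a)^{N-1}>(N-1)!\;a_1\cdots a_N\qquad(N\ge3).
\end{equation}
By \eqref{eq:AG}, improving the constant in \eqref{eq:Ro} is the same problem as bounding $\theta_d$ from below. To the best of my knowledge, the state of the art is as follows.

\emph{Exact values.} We have $\theta_1=1$ and $\theta_2=3/2$ (F\'ary \cite{Fa}; see Davison \cite{Da} for the Frobenius form). A recent computer-assisted proof by Xue \cite{Xu} gives $\theta_3=125/63$.

\emph{Lower bounds.} Xue and Zong \cite{XZ} proved $\theta_d\ge1+2^{-3d-7}$. Fu, Xue and Zong \cite{FXZ}, building on \cite{FFZ}, proved $\theta_4\ge343/264$. They also state \cite[Remark 1.1]{FXZ} that their method gives
\begin{equation}\label{eq:FXZ}
\theta_d\ge\frac{d}{d-1+\left(\frac{d-1}{2d-1}\right)^{d-1}} .
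\end{equation}
The right side is less than $1+1/(d-1)$. For coverings by arbitrary translates of a tetrahedron, Li, Fu and Zhang \cite{LFZ} proved the lower bound $1+\sqrt2/1152$.

\emph{Upper bounds.} For large $d$,
\begin{equation}\label{eq:upper}
\theta_d\le Cd(\log d)^{1+\log_2e}
\qquad\text{and}\qquad
\theta_d\le Cd\log d\,(\log\log d)^{10/3+o(1)} .
\end{equation}
The first bound is Gritzmann's theorem \cite{Gr} applied to the regular simplex; see \cite[Section 9]{DF}. The second is due to Li and Liu \cite[Theorem 1.2]{LL} and holds for all convex bodies. They also announce a smaller exponent of $\log\log d$, which makes no difference below.

So $\theta_d$ was known only to lie between $1+o(1)$ and $d^{1+o(1)}$. Correspondingly, $e\rho_d-d$ was known only to lie between $(\frac12+o(1))\log d$ and $(\frac32+o(1))\log d$; compare \cite[Section 1]{St}.

\subsection{New results}

We show that $(N-1)!$ in \eqref{eq:Ro} can be replaced by a constant times $N!$. The density of a general covering $X+\Delta=\R^d$ is taken to be
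$\liminf_{T\to\infty}\vol(\Delta)\,\#(X\cap[-T,T]^d)/(2T)^d$.

\begin{theorem}\label{thm:main}
\textup{(a)} For every $d\ge1$, every covering of $\R^d$ by translates of $\Delta$ has density at least
\[
\kappa_d=\frac{d^d}{(d+1)^{d-1}}>\frac{d+1}{e}.
\]
For every $N\ge2$ and every $a$,
\[
f(a)\ \ge\ \frac{N-1}{N}\,\bigl(N!\;a_1\cdots a_N\bigr)^{1/(N-1)} .
\]
\textup{(b)} As $d\to\infty$, every such covering has density at least $e^{-\gamma}d-O(\log^2d)$. Uniformly in $a$,
\[
f(a)^{N-1}\ \ge\ \Bigl(e^{-\gamma}-O\Bigl(\frac{\log^2N}{N}\Bigr)\Bigr)\,N!\;a_1\cdots a_N .
\]
\end{theorem}

Part (a) is an equality for $N=2$. It improves the known lower bound for $\rho_d$ for every $d\ge4$, that is, whenever the exact value is unknown. The table lists the lower bounds for $\theta_d$, rounded down.
\[
\begin{array}{c|cccc}
d&4&5&10&100\\\hline
\text{previous bound \eqref{eq:FXZ}}&1.29&1.23&1.11&1.01\\
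\kappa_d&2.04&2.41&4.24&37.34
\end{array}
\]
For arbitrary translates of a tetrahedron, it raises the lower bound from $1.0012\ldots$ to $27/16$. Theorem \ref{thm:main} is an analogue for simplices of the Coxeter--Few--Rogers bound $(e^{-3/2}+o(1))d$ for balls \cite{CFR}.

Together with \eqref{eq:upper}, it gives $\theta_d=d^{1+o(1)}$ and determines the second term of the Aliev--Gruber constant.

\begin{theorem}\label{thm:rho}
As $d\to\infty$,
\[
\rho_d=\frac de+\frac{3}{2e}\log d+O(\log\log d).
\]
More precisely,
\[
\tfrac12\log(2\pi)-\gamma-o(1)\ \le\ e\rho_d-d-\tfrac32\log d\ \le\ (1+o(1))\log\log d .
\]
\end{theorem}

The method also applies to the \emph{genus} $n(a)$, the number of non-representable positive integers. Define the analogue of $\rho_d$ by
\[
\nu_d=\inf_a\frac{n(a)+\frac12(a_1+\dots+a_N-1)}{(a_1\cdots a_N)^{1/d}} .
\]

\begin{theorem}\label{thm:genus}
For every $d\ge1$ we have $\rho_d\ge(d+1)^{1/d}\,\nu_d$. As $d\to\infty$,
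\[
e\nu_d=d+\tfrac12\log(2\pi d)-\gamma+O\Bigl(\frac{\log^2d}{d}\Bigr).
\]
\end{theorem}

The standard volume argument gives only a lower bound with $-1$ in place of $-\gamma$.

\subsection{Method}

The main step is Proposition \ref{prop:cones}. It bounds the \emph{maximum} distance to a point set from below by an average of \emph{mean} distances to $N$ other point sets, each $N$ times sparser. The volume bound for the mean distance then gives Theorem \ref{thm:main}(a). For part (b) we show that, in high dimension, no point set has a noticeably smaller mean distance than a random lattice.

Several ingredients are borrowed. Describing simplices by the positions of their $N$ facets is standard in the theory of maximal lattice-free simplices \cite{BHS}. A partition according to the smallest coordinate appears in \cite{FXZ}, where it is used to estimate the volume of a single tile. Our use of it is analogous to the deletion method for independent sets. That method, and the use of Harris's inequality to bound the probability that no bad event occurs, are standard in probabilistic combinatorics \cite{AS}.

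\section{Preliminaries}

Inequalities between vectors are coordinatewise. We write $\sigma(z)$ for the sum of the coordinates of $z$, and $t_+=\max(t,0)$.

A set $X\subset\R^d$ is \emph{periodic} if it is a non-empty finite union of cosets of a full-rank lattice $L$. Let $\delta(X)$ be its number of points per unit volume. The symbols $\Pb_x$ and $\E_x$ refer to a point $x$ chosen uniformly in a fundamental domain of $L$. For measurable $\psi\ge0$,
\begin{equation}\label{eq:unfold}
\E_x\sum_{p\in X}\psi(x-p)=\delta(X)\int_{\R^d}\psi .
\end{equation}
Define
\[
D_X(x)=\min\{\sigma(x-p):p\in X,\ x-p\ge0\}=\min\{t\ge0:x\in X+t\Delta\}.
\]
This function is measurable and $L$-periodic. It is bounded, since a large dilate of $\Delta$ contains a fundamental domain of $L$. Put
\[
R(X)=\sup_xD_X(x),\qquad M(X)=\E_xD_X(x),\qquad U_X(s)=\Pb_x(D_X(x)>s)\quad(s\in\R).
\]
Thus $R(X)$ is the least $t$ with $X+t\Delta=\R^d$. For $s\ge0$, $U_X(s)$ is the proportion of space not covered by $X+s\Delta$. Also $M(X)=\int_0^\infty U_X(s)\,ds$.

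\subsection{The lattice of a Frobenius problem}

Let
\[
L_a=\Bigl\{z\in\Z^d:\sum_{i\le d}a_iz_i\equiv0\pmod{a_N}\Bigr\},\qquad
\Lambda_a=\diag(a_1,\dots,a_d)\,L_a .
\]
Since the $a_i$ are coprime, $L_a$ has index $a_N$ in $\Z^d$. Hence $\det\Lambda_a=a_1\cdots a_N$. The first identity below is Kannan's \cite{Ka}, and the second is a form of Selmer's genus formula \cite{Se}. We include the short proof.

\begin{lemma}\label{lem:frob}
$R(\Lambda_a)=f(a)$ and $M(\Lambda_a)=n(a)+\frac12(a_1+\dots+a_N-1)$.
\end{lemma}

\begin{proof}
For $0\le j<a_N$ let $w_j$ be the least representable integer congruent to $j$ modulo $a_N$. No representation of $w_j$ uses $a_N$. The non-representable integers in this class are exactly those below $w_j$. Therefore
\[
g(a)=\max_jw_j-a_N,\qquad
n(a)=\sum_j\frac{w_j-j}{a_N}=\frac1{a_N}\sum_jw_j-\frac{a_N-1}2 .
\]
Let $z\in\Z^d$ satisfy $\sum_{i\le d}a_iz_i\equiv j\pmod{a_N}$, and let $u\in[0,1)^d$. For $l\in L_a$ we have $z+u-l\ge0$ if and only if $z-l\ge0$. So
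\[
D_{\Lambda_a}\bigl(\diag(a_1,\dots,a_d)(z+u)\bigr)=w_j+\sum_{i\le d}a_iu_i .
\]
Now take the supremum and the mean over $j$ and $u$.
\end{proof}

\subsection{Symmetric coordinates}

Identify $\R^d$ with $H=\{v\in\R^N:\sigma(v)=0\}$ by appending the coordinate $v_N=-(v_1+\dots+v_d)$. Deleting any one of the $N$ coordinates is then a volume-preserving map $H\to\R^d$. For $z\in\R^N$ put
\[
\Delta(z)=\{v\in H:v+z\ge0\}.
\]
If $\sigma(z)<0$, this set is empty. Otherwise it equals $\sigma(z)\Delta-(z_1,\dots,z_d)$, a translate of $\sigma(z)\Delta$. Hence for all $z\in\R^N$,
\begin{equation}\label{eq:translate}
\vol\Delta(z)=\frac{\sigma(z)_+^d}{d!},\qquad
\Pb_x\bigl(x\notin X+\Delta(z)\bigr)=U_X(\sigma(z)).
\end{equation}
This is the property of the simplex on which everything rests: its facets can be moved independently, and only the sum of the displacements matters.

\section{From the maximum distance to the mean distance}

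For $1\le i\le N$ define
\[
C_i=\{v\in H:v_i=\min_jv_j\},\qquad
A_i:H\to\R^d,\quad A_iv=(v_j-v_i)_{j\ne i}.
\]
The cones $C_i$ cover $H$. In the coordinates $(v_j)_{j\ne i}$, the matrix of $A_i$ is the identity plus the all-ones matrix, which has determinant $N$. Consequently
\begin{equation}\label{eq:Ai}
\delta(A_iX)=\delta(X)/N,\qquad
A_iv\ge0\iff v\in C_i,\qquad
\sigma(A_iv)=-Nv_i .
\end{equation}

\begin{proposition}\label{prop:cones}
For every periodic set $X$,
\[
R(X)\ \ge\ \frac1N\sum_{i=1}^NM(A_iX).
\]
\end{proposition}

\begin{proof}
Fix $x\in H$ and put
\[
T_i=\min\{-v_i:\ v\in(x-X)\cap C_i\}.
\]
By \eqref{eq:Ai}, this minimum exists and equals $D_{A_iX}(A_ix)/N$. We claim that
\begin{equation}\label{eq:claim}
T_1+\dots+T_N\le R(X).
\end{equation}
If not, choose $z\in\R^N$ with $\sigma(z)=R(X)$ and $z_i<T_i$ for all $i$. The set $\Delta(z)$ is a translate of $R(X)\Delta$, so $X+\Delta(z)=H$. Hence some $v\in x-X$ lies in $\Delta(z)$. This means that
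\[
-v_i\le z_i<T_i\qquad\text{for all }i.
\]
But $v\in C_i$ for some $i$, and for this $i$ we have $T_i\le-v_i$ by definition. This contradiction proves \eqref{eq:claim}.

If $x$ is uniform in a fundamental domain of the period lattice $L$, then $A_ix$ is uniform in a fundamental domain of $A_iL$. Averaging \eqref{eq:claim} over $x$ gives the result.
\end{proof}

Define
\[
m_d=\inf_Y\ M(Y)\Bigl(\frac{\delta(Y)}{d!}\Bigr)^{1/d},
\]
where $Y$ runs over all periodic subsets of $\R^d$. The quantity under the infimum is invariant under dilation of $Y$. Proposition \ref{prop:cones} and \eqref{eq:Ai} give $R(X)\ge m_d\,(N\,d!/\delta(X))^{1/d}$, that is,
\begin{equation}\label{eq:key}
\frac{\delta(X)\,R(X)^d}{d!}\ \ge\ N\,m_d^{\,d}\qquad\text{for every periodic }X .
\end{equation}

\begin{corollary}\label{cor:transfer}
For every $a$ we have $f(a)^d\ge m_d^{\,d}\,N!\,a_1\cdots a_N$. Every covering of $\R^d$ by translates of $\Delta$ has density at least $Nm_d^{\,d}$.
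\end{corollary}

\begin{proof}
For the first statement, take $X=\Lambda_a$ in \eqref{eq:key} and use Lemma \ref{lem:frob}.

For the second, let $X+\Delta=\R^d$, let $T\ge1$, and put $X_T=X\cap[-T,T]^d$. We may assume that every $X_T$ is finite. Since $\Delta\subset[0,1]^d$, the set $X_T+\Delta$ contains $[-T+1,T]^d$. So the periodic set $Y=X_T+(2T-1)\Z^d$ satisfies $R(Y)\le1$ and $\delta(Y)\le\#X_T/(2T-1)^d$. Apply \eqref{eq:key} to $Y$ and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(a)}]
Let $Y$ be periodic, scaled so that $\delta(Y)=d!$. Applying \eqref{eq:unfold} to the indicator function of $s\Delta$ gives $U_Y(s)\ge1-s^d$ for $s\ge0$. Hence
\[
M(Y)\ge\int_0^1(1-s^d)\,ds=\frac d{d+1}.
\]
So $m_d\ge d/(d+1)$, and Corollary \ref{cor:transfer} gives both assertions. The inequality $\kappa_d>(d+1)/e$ is equivalent to $(1+1/d)^d<e$.
\end{proof}

The same inequality applies to the degree--diameter problem.

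\begin{corollary}
If the Cayley digraph of a finite abelian group $G$ with respect to $d$ generators has diameter $k$, then
\[
|G|\le\frac{(k+d)^d}{d!\,\kappa_d}<\frac{e\,(k+d)^d}{(d+1)!}.
\]
\end{corollary}

\begin{proof}
Let $L$ be the kernel of the surjection $\Z^d\to G$ given by the generators, so that $\det L=|G|$. Each integer vector is congruent modulo $L$ to a non-negative integer vector with coordinate sum at most $k$. Adding fractional parts gives $R(L)\le k+d$. Now use \eqref{eq:key} with $m_d\ge d/(d+1)$.
\end{proof}

\section{An asymptotically sharp bound for the mean distance}

We use Harris's inequality \cite{Ha} in the following standard form. Let $Z_1,\dots,Z_N$ be independent real random variables. Let $B_1,B_2,\dots$ be events whose indicators are coordinatewise non-increasing functions of $(Z_1,\dots,Z_N)$. Then
\[
\Pb\Bigl(\bigcap_jB_j\Bigr)\ge\prod_j\Pb(B_j).
\]
The countable case follows from the case of two events by induction and a monotone limit.

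\begin{proposition}\label{prop:mean}
Let $X\subset\R^d$ be periodic with $\delta(X)=d!/d^d$. For every $b>0$,
\[
M(X)\ \ge\ d-\gamma-\log\zeta(1+b)-\frac{\pi^2b^2}{12N},
\]
where $\zeta$ is the Riemann zeta function.
\end{proposition}

\begin{proof}
Write $\delta=\delta(X)$. By \eqref{eq:translate} and the inequality $t_+\le e^{t-1}$,
\begin{equation}\label{eq:exp}
\delta\vol\Delta(z)=\bigl(\sigma(z)_+/d\bigr)^d\le e^{\sigma(z)-d}\qquad(z\in\R^N).
\end{equation}

We move the facets at random. Put $\beta=b/N$. Let $\xi,\xi_1,\dots,\xi_N$ be independent exponential variables of mean $1$, also independent of $x$, and let
\[
Z=(\beta\log\xi_1,\dots,\beta\log\xi_N).
\]
Since $\E\log\xi=-\gamma$ and $\E\,\xi^\beta=\Gamma(1+\beta)$, we have
\begin{equation}\label{eq:moments}
\E\,\sigma(Z)=-\gamma b,\qquad \E\,e^{\sigma(Z)}=\Gamma(1+\beta)^N .
\end{equation}
Fix $s\in\R$, put $W=Z+(0,\dots,0,s)$, and define $q(v)=\Pb_Z(v\in\Delta(W))$ for $v\in H$. We have $q(v)<1$, because the $Z_i$ are unbounded below.

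\smallskip\noindent\emph{Step 1: correlation.}
Fix $x$. For each $p\in X$, the event $x-p\notin\Delta(W)$ is non-increasing in $Z$. By Harris's inequality,
\[
\Pb_Z\bigl(x\notin X+\Delta(W)\bigr)\ \ge\ \prod_{p\in X}\bigl(1-q(x-p)\bigr)
=\exp\Bigl(-\sum_{k\ge1}\frac1k\sum_{p\in X}q(x-p)^k\Bigr).
\]
Average over $x$. On the left use Fubini's theorem and \eqref{eq:translate}. On the right use Jensen's inequality and \eqref{eq:unfold}. This gives
\begin{equation}\label{eq:HJ}
\E_Z\,U_X(s+\sigma(Z))\ \ge\ \exp\Bigl(-\sum_{k\ge1}\frac{\delta}{k}\int_Hq(v)^k\,dv\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: the integrals.}
Let $W^{(k)}$ be the coordinatewise minimum of $k$ independent copies of $W$. The intersection of the $k$ corresponding simplices is $\Delta(W^{(k)})$. Hence $q(v)^k=\Pb(v\in\Delta(W^{(k)}))$.

The minimum of $k$ independent copies of $\xi$ has the law of $\xi/k$. So $\sigma(W^{(k)})$ has the law of $s+\sigma(Z)-b\log k$. By \eqref{eq:exp} and \eqref{eq:moments},
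\[
\delta\int_Hq(v)^k\,dv=\delta\,\E\vol\Delta(W^{(k)})\le e^{s-d}\,k^{-b}\,\Gamma(1+\beta)^N .
\]
Put $K=\zeta(1+b)\,\Gamma(1+\beta)^N$. Then \eqref{eq:HJ} yields
\begin{equation}\label{eq:tail}
\E_Z\,U_X(s+\sigma(Z))\ \ge\ \exp(-Ke^{s-d})\qquad\text{for every }s\in\R .
\end{equation}

\smallskip\noindent\emph{Step 3: expectations.}
The left side of \eqref{eq:tail} equals $\Pb(D_X(x)-\sigma(Z)>s)$. The right side equals $\Pb(d-\log K+\log\xi>s)$. So the first random variable stochastically dominates the second. Both are integrable, and taking expectations gives
\[
M(X)+\gamma b\ \ge\ d-\log K-\gamma .
\]
Finally, $(\log\Gamma)'(1)=-\gamma$, and $(\log\Gamma)''(1+t)=\sum_{j\ge1}(j+t)^{-2}\le\pi^2/6$ for $t\ge0$. Hence $\log\Gamma(1+\beta)\le-\gamma\beta+\pi^2\beta^2/12$, and
\[
\log K\le\log\zeta(1+b)-\gamma b+\frac{\pi^2b^2}{12N}.
\]
The terms $\gamma b$ cancel, and the proposition follows.
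\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(b)}]
Take $b=\log_2N\ge1$. Then
\[
\log\zeta(1+b)\le\zeta(1+b)-1\le2^{-1-b}+\int_2^\infty t^{-1-b}\,dt\le\frac2N .
\]
Since $\pi^2<12$, Proposition \ref{prop:mean} gives
\begin{equation}\label{eq:md}
m_d\ \ge\ 1-\frac{\gamma+\varepsilon_d}{d},\qquad \varepsilon_d=\frac{2+(\log_2N)^2}{N}.
\end{equation}
Thus $m_d^{\,d}\ge e^{-\gamma}-O(\log^2d/d)$ as $d\to\infty$. Apply Corollary \ref{cor:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rho}]
By \eqref{eq:AG} and Stirling's formula,
\[
e\rho_d=d\exp\Bigl(\frac{\frac12\log(2\pi d)+\log\theta_d}{d}+O(d^{-2})\Bigr).
\]
By \eqref{eq:upper} we have $0\le\log\theta_d=O(\log d)$. Expanding the exponential gives
\[
e\rho_d=d+\tfrac32\log d+\tfrac12\log(2\pi)+\log\frac{\theta_d}{d}+O\Bigl(\frac{\log^2d}{d}\Bigr).
\]
Theorem \ref{thm:main}(b) gives $\log(\theta_d/d)\ge-\gamma-o(1)$. The first bound in \eqref{eq:upper} gives $\log(\theta_d/d)\le O(\log\log d)$, and the second gives $\log(\theta_d/d)\le(1+o(1))\log\log d$.
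\end{proof}

\section{The genus: proof of Theorem \ref{thm:genus}}

We use three known results. In (B) and (C), $\E_\Lambda$ denotes the average over lattices $\Lambda\subset\R^d$ of a fixed determinant, with respect to the $\mathrm{SL}_d(\R)$-invariant probability measure.

\begin{itemize}
\item[(A)] (Aliev and Gruber \cite[Theorem 1.2]{AG}, after Schinzel \cite{Sc}.) Let $L\subset\Q^d$ be a full-rank lattice, and let $0<\alpha_1\le\dots\le\alpha_d\le1$ be rational. There is a sequence of coprime vectors $a$ along which $a_i/a_N\to\alpha_i$ and suitable dilates of $L_a$ converge to $L$.

\item[(B)] (Rogers and Schmidt; see \cite[Theorem 2.3]{ORW}.) Put $\eta=\frac d4\log\frac{27}{16}-3\log d$. For large $d$, if $J$ is a Borel set with $V=\vol(J)/\det\Lambda\le\eta$, then the expected proportion of space not covered by $\Lambda+J$ is $e^{-V}+O(e^{-\eta})$.

\item[(C)] (Siegel \cite{Si}.) For $d\ge2$ and integrable $\psi\ge0$, we have $\E_\Lambda\sum_{v\in\Lambda\setminus\{0\}}\psi(v)=(\det\Lambda)^{-1}\int\psi$.
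\end{itemize}

\begin{lemma}\label{lem:nu}
$\nu_d=\inf_\Lambda M(\Lambda)/(\det\Lambda)^{1/d}$, where $\Lambda$ runs over all full-rank lattices in $\R^d$.
\end{lemma}

\begin{proof}
The inequality $\ge$ follows from Lemma \ref{lem:frob}.

For the converse we first show that $M$ is upper semicontinuous on lattices. Let $B_j\to B$ be invertible matrices. We have
\[
M(B\Z^d)=\int_{[0,1)^d}D_{B\Z^d}(Bu)\,du .
\]
For almost every $u$, none of the vectors $B(u-z)$ with $z\in\Z^d$ has a zero coordinate. For such $u$, a vector $B(u-z)$ attaining the minimum $D_{B\Z^d}(Bu)$ is strictly positive. So $B_j(u-z)\ge0$ for large $j$, and therefore
\[
\limsup_jD_{B_j\Z^d}(B_ju)\le D_{B\Z^d}(Bu).
\]
The functions $D_{B_j\Z^d}$ are uniformly bounded, because one fixed dilate of $\Delta$ contains a translate of every $B_j[0,1]^d$. The reverse Fatou lemma gives $\limsup_jM(B_j\Z^d)\le M(B\Z^d)$.

Let $c$ exceed the infimum in the statement. The set of lattices with $M(\Lambda)<c(\det\Lambda)^{1/d}$ is non-empty, open and invariant under dilation. In particular it contains a lattice $\Lambda\subset\Q^d$. Apply (A) with $\alpha_i=i/N$ and $L=\diag(\alpha_1,\dots,\alpha_d)^{-1}\Lambda$. Suitable dilates of $\Lambda_a$ then converge to $\Lambda$, so some $\Lambda_a$ lies in this set. By Lemma \ref{lem:frob}, $\nu_d<c$.
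\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Each $A_i\Lambda_a$ is a lattice of determinant $Na_1\cdots a_N$. Proposition \ref{prop:cones} and Lemmas \ref{lem:frob} and \ref{lem:nu} give $f(a)\ge\nu_d(Na_1\cdots a_N)^{1/d}$. Hence $\rho_d\ge N^{1/d}\nu_d$.

For the asymptotic formula, Lemma \ref{lem:nu} and \eqref{eq:md} give the lower bound
\begin{equation}\label{eq:nulow}
\nu_d\ge(d!)^{1/d}m_d\ge\frac{(d!)^{1/d}}{d}\,(d-\gamma-\varepsilon_d).
\end{equation}

For the upper bound, let $d$ be large and let $\Lambda$ be a random lattice of determinant $d^d/d!$. Put $V(s)=\vol(s\Delta)/\det\Lambda=(s/d)^d$. Then
\begin{equation}\label{eq:U1}
\E_\Lambda U_\Lambda(s)\le e^{-V(s)}+O(e^{-\eta})\qquad(s\ge0).
\end{equation}
For $V(s)\le\eta$ this is (B). For larger $s$ it follows from the case $V(s)=\eta$, since $U_\Lambda$ is non-increasing.

To control large $s$, let $Q$ be the number of $p\in\Lambda$ with $x-p\in s\Delta$. By \eqref{eq:unfold} and (C), we have $\E_\Lambda\E_xQ=V(s)$ and
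\[
\E_\Lambda\E_xQ^2=\frac1{\det\Lambda}\,\E_\Lambda\sum_{v\in\Lambda}\vol\bigl(s\Delta\cap(s\Delta+v)\bigr)=V(s)+V(s)^2 .
\]
Chebyshev's inequality gives $\E_\Lambda U_\Lambda(s)=\Pb(Q=0)\le1/V(s)$. Use this bound for $s\ge2d$, and \eqref{eq:U1} for $s\le2d$. Then
\begin{align*}
\E_\Lambda M(\Lambda)
&\le\int_0^\infty e^{-(s/d)^d}\,ds+O(de^{-\eta})+\int_{2d}^\infty(d/s)^d\,ds\\
&=d\,\Gamma(1+1/d)+O(de^{-\eta})+O(2^{-d})\\
&=d-\gamma+O(1/d).
\end{align*}
By Lemma \ref{lem:nu},
\begin{equation}\label{eq:nuup}
\nu_d\le\frac{(d!)^{1/d}}{d}\,\bigl(d-\gamma+O(1/d)\bigr).
\end{equation}
Stirling's formula gives
\[
\frac{e\,(d!)^{1/d}}{d}=1+\frac{\log(2\pi d)}{2d}+O\Bigl(\frac{\log^2d}{d^2}\Bigr).
\]
Inserting this into \eqref{eq:nulow} and \eqref{eq:nuup} completes the proof.
\end{proof}

\paragraph{What remains open.}
We have shown that $(e^{-\gamma}-o(1))d\le\theta_d$, while $\theta_d\le d(\log d)^{1+o(1)}$ by \eqref{eq:upper}. We do not decide whether $\theta_d/d$ is bounded, that is, whether the error term in Theorem \ref{thm:rho} is $O(1)$. By \eqref{eq:nulow} and \eqref{eq:nuup} we have $m_d^{\,d}\to e^{-\gamma}$, so \eqref{eq:key} alone cannot give a constant larger than $e^{-\gamma}$.

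\end{document}
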